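\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tB}{\tilde{B}}
\newcommand{\eps}{\varepsilon}

\title{Chaos in Randomly Forced Rayleigh-B\'enard Convection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Boussinesq equations for a fluid heated from
below between stress-free plates and driven by additive white noise. For every
sufficiently small Prandtl number we find an open set of Rayleigh numbers,
aspect ratios and noise strengths on which the unique invariant measure has a
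strictly positive top Lyapunov exponent. The exponent is that of the full
partial differential equation, and the spatial spectrum of the noise is not
tuned. The proof combines a predator-prey structure for two competing roll
patterns, a Fisher information identity, and an anti-concentration estimate
which keeps perturbations from being lost to small scales.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rayleigh \cite{Ray16} explained the onset of convection in a layer heated from
below by linearizing the Boussinesq equations between stress-free plates.
Lorenz \cite{Lor63} kept three Fourier modes of the same problem and found that
nearby solutions separate exponentially. His system became the standard example
of chaos, but it is an unreliable guide to the equations it came from. In
two-dimensional simulations its chaotic regime disappears once further modes are
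restored \cite{CHLO84}.

Random forcing gives the question of chaos in convection a precise form.
F\"oldes, Glatt-Holtz, Richards and Whitehead \cite{FGRW16} proved that
sufficiently rich noise leaves the Boussinesq system with a single invariant
measure; see also \cite{FGRT15,FS21}. They then bounded the heat transport of
this measure, a line continued in \cite{FP26}. When the invariant measure is
unique, the rate at which two flows driven by the same noise separate is also a
single number. Its sign decides whether convection is predictable.

We consider the system
\begin{align}
\frac1{Pr}(du+u\cdot\nabla u\,dt)+\nabla p\,dt
 &=(\Delta u+Ra\,\theta\,\hat e_2)\,dt+\eps\sum_k\tilde\sigma_k\,d\tilde W^k,
 \quad\nabla\cdot u=0,\label{eq:u}\\
d\theta+u\cdot\nabla\theta\,dt
 &=(\Delta\theta+u_2)\,dt+\eps\sum_k\sigma_k\,dW^k\label{eq:theta}
\end{align}
on $\mathcal D=(\mathbb R/L\mathbb Z)\times[0,1]$. Here $\theta$ is the
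deviation of the temperature from the conductive profile. We impose Rayleigh's
boundary conditions and remove the conserved horizontal momentum:
\begin{equation}\label{eq:bc}
u_2=\partial_2u_1=\theta=0\ \text{ for }x_2=0,1,\qquad\int_{\mathcal D}u_1\,dx=0 .
\end{equation}
The $W^k,\tilde W^k$ are independent Brownian motions. The $\sigma_k$ and
$\tilde\sigma_k$ are multiples of the normalized Laplace and Stokes
eigenfunctions, whose temperature or stream function is proportional to
\[
\cos(2\pi jx_1/L)\sin(n\pi x_2)\quad\text{or}\quad
\sin(2\pi jx_1/L)\sin(n\pi x_2),\qquad j\ge0,\ n\ge1 .
\]
In each family the multiplier depends only on $(j,n)$, so the noise is
horizontally homogeneous. We assume that all multipliers lie between
$c(j+n)^{-s_0}$ and $C(j+n)^{-9}$ for some $s_0\geq 9$ and $c,C>0$. They are
otherwise arbitrary, and are fixed once and for all.

Let $J_t$ be the derivative of the solution $(u,\theta)(t)$ with respect to its
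initial value, as an operator on $L^2$. If the initial value is distributed
according to an ergodic invariant measure, the limit
\[
\lambda_1=\lim_{t\to\infty}\frac1t\log\|J_t\|\in[-\infty,\infty)
\]
exists almost surely and is constant. The inequality $\lambda_1>0$ is called
\emph{Eulerian chaos}.

Eulerian chaos is known for Galerkin truncations of the stochastic Navier-Stokes
equations \cite{BBPS22a,BPS24}. For untruncated equations, the known positive
exponents describe particle paths \cite{BBPS22b,CZ26}, or the instability of an
invariant subspace to which the noise is confined \cite{HS26}. For the Eulerian
exponent there are lower bounds which show that it is finite \cite{HPRY24}, and
unique ergodicity of the associated projective process \cite{LLL26,PSR26}. For
deterministic Kolmogorov flow, Cadiot \cite{Cad26} has given a computer-assisted
proof of a homoclinic tangle. We know of no published proof that $\lambda_1>0$
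for the unique invariant measure of an untruncated fluid equation with additive
noise.

To state our result, recall that rolls of wavenumber $k$ grow when $Ra$ exceeds
$\mathcal R(k)=(k^2+\pi^2)^3/k^2$. Fix an integer $m\ge1$ and put
$k_1=2\pi m/L$, $k_2=2\pi(m+1)/L$. Let $L_m$ be the period at which
$\mathcal R(k_1)=\mathcal R(k_2)$, and let $Ra_m$ be the common value. For
example, $L_1\approx4.05$ and $Ra_1\approx769$. Near $(Ra_m,L_m)$ the linear
growth rates $\mu_1,\mu_2$ of these two rolls are local coordinates for
$(Ra,L)$.

\begin{Thm}\label{thm:main}
Fix $m\geq1$. There is $Pr_0>0$ such that for each $Pr\in(0,Pr_0)$ there are
$q_1,q_2,c>0$ with the following property. Suppose that $(Ra,L)$ is sufficiently
close to $(Ra_m,L_m)$, that $\mu_2>0$, and that
\[
|\mu_1/\mu_2+q_1|+|\eps/\mu_2-q_2|<c .
\]
Then \eqref{eq:u}--\eqref{eq:bc} has a unique invariant measure, and
\[
\lambda_1\ge c\,\mu_2>0 .
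\]
\end{Thm}

The parameters $(Ra,L,\eps)$ in Theorem \ref{thm:main} form an open set which
accumulates at $(Ra_m,L_m,0)$. Chaos therefore occurs arbitrarily close to the
onset of convection, and with arbitrarily weak noise.

The mechanism is as follows. At small Prandtl number an isolated roll saturates
only weakly, while conservation of energy and enstrophy forces the narrower roll
to feed the wider one. After rescaling, the complex amplitudes $z_1,z_2$ of the
two rolls, with $I_j=|z_j|^2$, formally satisfy
\begin{equation}\label{eq:amp}
\begin{aligned}
dz_1&=\tfrac12z_1\big((I_2-1)-\gamma_1(I_1-1)\big)\,d\tau+\eta_1\,d\beta_1,\\
dz_2&=\tfrac12z_2\big(-(I_1-1)-\gamma_2(I_2-1)\big)\,d\tau+\eta_2\,d\beta_2 .
\end{aligned}
\end{equation}
Here $\gamma_1,\gamma_2$ are of order $Pr^2$, and the real and imaginary parts
of $\beta_1,\beta_2$ are independent standard Brownian motions. This is a weakly
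damped Lotka-Volterra system. Without noise its solutions converge to steady
states. With noise they do not synchronize.

\begin{Thm}\label{thm:amp}
For each $M\ge1$ there is $\gamma_0>0$ such that, if $\gamma<\gamma_0$ and
$\gamma_1,\gamma_2,\eta_1^2,\eta_2^2\in[\gamma/M,M\gamma]$, then the top
Lyapunov exponent $\lambda$ of \eqref{eq:amp} satisfies $\lambda>\gamma$.
\end{Thm}

The two-roll interaction goes back to \cite{Seg62,KG83}. That shear and noise
together produce chaos is known from \cite{BG02,CE23}. Our proof of Theorem
\ref{thm:amp} rests on the Fisher information identity of Bedrossian, Blumenthal
and Punshon-Smith \cite{BBPS22a}. We do not need their hypoelliptic regularity
theory, because a first integral confines the limiting measure to a
hypersurface.

Theorem \ref{thm:main} does not follow from Theorem \ref{thm:amp} by the usual
justification of amplitude equations \cite{BH04}, which controls only finite-time
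exponents \cite{BN23}. Gaussian noise drives the fluid far from onset infinitely
often. During such an excursion a perturbation may be carried to small scales,
where it could lose more than it has gained in all the time before. We show that
the noise returns it to the two critical rolls at a cost which is only
logarithmic in the wavenumber reached. The idea that nondegenerate noise
destabilizes high frequencies in this way is due to Hairer and Rosati
\cite{HR23}; see also \cite{HPRY24}. We implement it by a Cameron-Martin
argument.

The limits of the result should be clear. The plates are stress-free, rather
than no-slip as in \cite{FGRW16}. All modes are forced, although the high ones
may be forced very weakly. We prove nothing about large Rayleigh numbers.

The paper is arranged as follows. Section \ref{sec:frame} sets up the problem,
and Section \ref{sec:apriori} contains the a priori estimates and the uniqueness
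of the invariant measure. In Section \ref{sec:amp} we derive \eqref{eq:amp} and
prove Theorem \ref{thm:amp}. Section \ref{sec:return} establishes the return of
perturbations to the critical modes. Theorem \ref{thm:main} is proved in Section
\ref{sec:main}.

\section{Mathematical Framework}\label{sec:frame}

\subsection{Functional Setting}

We extend $u_1$ evenly, and $u_2,\theta$ oddly, across the plates. All functions
are then periodic, and $\Delta$ commutes with the Leray projection $\mathcal P$.
Let $H$ be the space of mean zero pairs $U=(u,\theta)$ in $L^2$ with these
symmetries and with $\nabla\cdot u=0$. We give it the inner product
\[
\langle U,V\rangle=\int_{\mathcal D}(u\cdot v+Pr\,Ra\,\theta\vartheta)\,dx,
\qquad V=(v,\vartheta).
\]
The norm of $H$ is $\|\cdot\|$, and that of $H^s$ is $\|\cdot\|_s$. With
$\omega=\operatorname{curl}u$ we also put
\[
\|U\|_{X^0}^2=\|\omega\|_{L^2}^2+\|\theta\|_{L^2}^2,\qquad
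\|U\|_{X^1}^2=Pr\|\nabla\omega\|_{L^2}^2+\|\nabla\theta\|_{L^2}^2 .
\]
The system takes the form
\[
dU=F(U)\,dt+\eps\sigma\,dW,\qquad F(U)=\LL U+B(U,U),
\]
where
\[
\LL U=\big(Pr\Delta u+Pr\,Ra\,\mathcal P(\theta\hat e_2),\ \Delta\theta+u_2\big),
\qquad
B(U,V)=-\big(\mathcal P(u\cdot\nabla v),\ u\cdot\nabla\vartheta\big).
\]
The operator $\LL$ is self-adjoint and $\langle B(U,V),V\rangle=0$. We write
$\tB(U,V)=B(U,V)+B(V,U)$. The linearized equation is
\begin{equation}\label{eq:lin}
\xi'=\LL\xi+\tB(U,\xi),
\end{equation}
and $J_{t,t'}$ denotes its solution operator from time $t$ to time $t'$.

We take for granted the standard two-dimensional theory \cite{KS12,FGRT15}.
Solutions are global, depend smoothly on the data, and define a Feller
semigroup. The filtration is denoted by $\FF_t$.

Call a time interval \emph{$r$-calm} if
\[
\|U(t)\|_5\le r\quad\text{and}\quad\|U(t')-U(t)\|_1\le|t'-t|^{1/3}
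\]
for all $t,t'$ in it. Let $Z(t)$ be the $C^{1/3}([t,t+2];H^7)$ seminorm of
$\sigma W$. It has Gaussian tails. Parabolic smoothing for small data gives, for
all small $r$,
\begin{equation}\label{eq:calm}
\|U(t)\|\le r\ \text{ and }\ \eps Z(t)\le r
\quad\Longrightarrow\quad[t+\tfrac12,t+2]\text{ is $Cr$-calm.}
\end{equation}

\subsection{The Critical Modes}

Consider the modes with horizontal wavenumber $k\neq0$ and vertical index $n$,
and put $K^2=k^2+n^2\pi^2$. On these modes $\LL$ is a $2\times2$ matrix with
trace $-(1+Pr)K^2$ and determinant $Pr(K^4-Ra\,k^2/K^2)$. Modes with $k=0$ are
damped.

The function $\mathcal R$ decreases to its minimum $27\pi^4/4$ at $\pi/\sqrt2$
and then increases. At $(Ra_m,L_m)$ we therefore have
$k_1<\pi/\sqrt2<k_2\le2k_1$, and hence
\begin{equation}\label{eq:k2}
k_2^2<2\pi^2,\qquad Ra_m<27\pi^4/2 .
\end{equation}
Modes with $n\ge2$ are damped for $Ra<108\pi^4$. Thus $(k_1,1)$ and $(k_2,1)$ are
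the only marginal modes. The map $(Ra,L)\mapsto(\mu_1,\mu_2)$ is a local
diffeomorphism because $\mathcal R'(k_1)<0<\mathcal R'(k_2)$.

Let $E_c\cong\CC^2$ be the sum of the eigenspaces of $\mu_1$ and $\mu_2$, and let
$E_s$ be its orthogonal complement. We write $U_c=P_cU$ and $U_s=P_sU$ for the
projections. Near $(Ra_m,L_m)$ there are $g,c>0$ such that
\[
\langle\LL U_s,U_s\rangle\le-g\|U_s\|^2,\qquad
\langle\LL U_s,U_s\rangle\le-c\|U_s\|_1^2 .
\]
The field $B(U_c,U_c)$ contains only modes with $n=2$, so
\begin{equation}\label{eq:noquad}
P_cB(U_c,U_c)=0 .
\end{equation}

\subsection{Notation}

Outside Section \ref{sec:amp} the Prandtl number is fixed, and $\delta$ is a
small parameter with
\[
|\mu_1|+|\mu_2|\le C\delta^2,\qquad\delta^2/C\le\eps\le C\delta^2 .
\]
Constants $c,C$ may depend on $Pr$, $m$ and the noise multipliers, but not on
$\delta$. Every statement is made for sufficiently small $\delta$. We put
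$\beta=\delta^{15/16}$.

\section{A Priori Estimates}\label{sec:apriori}

\subsection{Bounds for the Boussinesq System}

Following the background method \cite{CD96}, we shift the temperature by a
multiple of $e_0=(0,-\sin2\pi x_2)$. For a small fixed $c_*>0$ put
\[
\EE_\rho=\|U-\rho e_0\|^2+c_*\rho\|\omega\|_{L^2}^2 .
\]

\begin{Prop}\label{prop:exp}
There are $c,C,\rho_0>0$ such that, for $C\delta^2\le\rho\le\rho_0$ and
$0<K\le c\rho/\eps^2$,
\begin{multline}\label{eq:exp}
\E\exp\Big(K\EE_\rho(t)+c\rho K\int_0^te^{-c\rho(t-t')}\|U\|_{X^1}^2\,dt'\Big)\\
\le\exp\Big(Ke^{-c\rho t}\EE_\rho(0)+CK\rho(1-e^{-c\rho t})\Big).
\end{multline}
\end{Prop}

\begin{proof}
In a critical roll, $\theta$ is a positive multiple of $u_2$. The horizontal
average of $u_2\theta$ for $U\in E_c$ is therefore comparable to
$\|U\|^2\sin^2\pi x_2$. It follows that
\[
\langle B(U,U),e_0\rangle=-2\pi Pr\,Ra\int u_2\theta\cos2\pi x_2\,dx
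\ge c\|U_c\|^2-C\|U_s\|^2 .
\]
Since $e_0\in E_s$ and $\LL e_0=-4\pi^2e_0$, we obtain
\begin{align*}
\langle F(U),U-\rho e_0\rangle
&\le(C\delta^2-c\rho)\|U_c\|^2-c\|U_s\|_1^2+C\rho(\|U_s\|+\|U_s\|^2)\\
&\le-c\rho\|U\|_1^2+C\rho^2 .
\end{align*}
The drift of $\|\omega\|_{L^2}^2$ is at most
$-Pr\|\nabla\omega\|_{L^2}^2+C\|U\|^2$. For small $c_*$, It\^o's formula thus
gives
\begin{equation}\label{eq:ito}
d\EE_\rho+2c\rho\big(\EE_\rho+\|U\|_{X^1}^2\big)dt\le C\rho^2dt+d\mathcal M,
\qquad d\langle\mathcal M\rangle\le C\eps^2\EE_\rho\,dt .
\end{equation}
Multiply by $Ke^{-c\rho(t-t')}$ and integrate in $t'$. The weight uses half of
the term $2c\rho\EE_\rho$. By the restriction on $K$, the other half dominates
the quadratic variation. The exponential supermartingale inequality now gives
\eqref{eq:exp}.
\end{proof}

\begin{Cor}\label{cor:stat}
There is a unique invariant measure. The stationary solution satisfies
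\[
\E\exp(c\|U\|^2/\delta^2)\le C .
\]
For each $t$, with probability at least $1-\delta^{10}$, the interval
$[t,t+\delta^{-3}]$ is $C\beta$-calm and $\|U_s\|\le C\beta^2$ on it.
\end{Cor}

\begin{proof}
Existence follows from \eqref{eq:ito} and the Krylov-Bogoliubov argument. For
uniqueness we use asymptotic coupling \cite{HMS11}, as in
\cite[Section 5]{FGRW16}. It suffices to drive any solution $\tilde U$ towards
any other solution $U$ by a Girsanov shift which is almost surely square
integrable.

Add to the equation for $\tilde U$ the feedback $-\ell\,\Pi_N(\tilde U-U)$, where
$\Pi_N$ projects onto wavenumbers at most $N$. For $N$ large in terms of $\ell$,
Ladyzhenskaya's inequality shows that $V=\tilde U-U$ satisfies
\[
\tfrac{d}{dt}\|V\|^2\le(C+C\|U\|_1^2-\ell)\|V\|^2 .
\]
By \eqref{eq:ito}, the long-time average of $\|U\|_1^2$ is almost surely bounded
by a deterministic constant. So $V$ decays exponentially when $\ell$ is large.
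All modes are forced, so the feedback is an admissible shift.

The moment bound is \eqref{eq:exp} with $\rho=C\delta^2$, $K=c\delta^{-2}$ and
$t\to\infty$. For each $n$, the inequalities $\|U(n)\|\le\beta$ and
$\eps Z(n)\le\beta^2$ therefore fail with probability at most
$C\exp(-c\delta^{-1/8})$. Take a union bound over the integers $n$ in
$[t-\delta^{-1},t+\delta^{-3}]$. The last assertion follows from \eqref{eq:calm}
and Duhamel's formula on $E_s$.
\end{proof}

\subsection{Bounds for the Linearized System}

Let $\xi$ be a nonzero solution of \eqref{eq:lin}. We measure its frequency by
\[
\Lambda=1+\|\xi\|_{X^1}^2/\|\xi\|_{X^0}^2 .
\]

\begin{Lem}\label{lem:freq}
We have
\begin{equation}\label{eq:freq}
\Lambda'\le C(1+\|U\|_{X^1}^2)\Lambda,\qquad
\Big|\frac d{dt}\log\|\xi\|_{X^0}+\Lambda\Big|\le C(1+\|U\|_{X^1})\sqrt\Lambda .
\end{equation}
Moreover $\|\xi\|_{X^0}\le C\sqrt\Lambda\|\xi\|$ and
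$\|\xi\|_{X^1}\le C\Lambda\|\xi\|$.
\end{Lem}

\begin{proof}
This is the logarithmic convexity argument of \cite{BT73}. Write \eqref{eq:lin}
as $\xi'=-A\xi+\mathcal B\xi$, where $A=\operatorname{diag}(-Pr\Delta,-\Delta)$
is self-adjoint on $X^0$. The vorticity form of the equation and the embedding
$H^2\subset L^\infty$ give
\[
\|\mathcal B\xi\|_{X^0}\le C(1+\|U\|_{X^1})\|\xi\|_{X^1} .
\]
This proves the second inequality in \eqref{eq:freq}. With
$\zeta=(A+1-\Lambda)\xi$ we have
\[
\|\xi\|_{X^0}^2\Lambda'=-2\|\zeta\|_{X^0}^2+2(\zeta,\mathcal B\xi)_{X^0}
\le\tfrac12\|\mathcal B\xi\|_{X^0}^2,
\]
which proves the first. The last two bounds follow by interpolation.
\end{proof}

On calm intervals the critical modes dominate.

\begin{Lem}\label{lem:cone}
Let $[0,T]$ be $r$-calm, with $r$ small, and put $\kappa=C(r+\delta^2)$.
\begin{enumerate}
\item[(i)] $\|J_{t,t'}\|_{H^j\to H^j}\le Ce^{\kappa(t'-t)}$ for $0\le j\le5$.
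\item[(ii)] If $\|\xi_s(0)\|\le\|\xi_c(0)\|$, then
$\|\xi_s(t)\|\le(e^{-gt/2}+Cr)\|\xi_c(t)\|$ on $[0,T]$.
\item[(iii)] If $\|\xi_s(T)\|>\|\xi_c(T)\|$, then
$\|\xi(T)\|\le2e^{-gT/2}\|\xi(0)\|$.
\item[(iv)] For each $e\in E_c$ there is $e'\in E_c$, with
$\|e'\|\le e^{\kappa T}\|e\|$, such that $\ell(t)=J_{t,T}^*e'$ satisfies
\[
\|\ell(0)-e\|_4\le Cr\|e\|,\qquad\sup_{[0,T]}\|\ell\|_4\le Ce^{\kappa T}\|e\| .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Since $B(U,\cdot)$ is antisymmetric,
\[
\tfrac d{dt}\|\xi_s\|\le-g\|\xi_s\|+Cr\|\xi\|,\qquad
\big|\tfrac d{dt}\|\xi_c\|\big|\le C(r+\delta^2)\|\xi\| .
\]
These inequalities give (i) for $j=0$, and parabolic smoothing gives it for the
other $j$. They also give (ii), and show that the cone
$\{\|\xi_s\|\le\|\xi_c\|\}$ is forward invariant. Outside this cone
$\|\xi_s\|$ decays at rate at least $g/2$, which proves (iii).

The adjoint equation satisfies the same inequalities backwards in time. An
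adjoint solution with terminal value $e'\in E_c$ therefore stays in the cone, and
$\|\ell_c\|$ changes at rate at most $\kappa$. Hence $e'\mapsto\ell_c(0)$ is
invertible, and we choose $e'$ with $\ell_c(0)=e$. On $E_s$ the semigroup
$e^{t\LL}$ maps $H^3$ to $H^4$ with norm at most $Ct^{-1/2}e^{-gt/2}$. Duhamel's
formula then gives $\|\ell_s(t)\|_4\le Cr\|\ell_c(t)\|$, which proves (iv).
\end{proof}

\section{Chaos for the Amplitude Equations}\label{sec:amp}

\subsection{The Cubic Terms}

The effective nonlinearity on $E_c$ is
\begin{equation}\label{eq:cubic}
\mathcal C(U_c)=-P_c\tB\big(U_c,\LL^{-1}B(U_c,U_c)\big).
\end{equation}
In this subsection $(Ra,L)=(Ra_m,L_m)$, so that $E_c=\ker\LL$ does not depend on
$Pr$. We use coordinates $z_1,z_2\in\CC$ in which $I_j=|z_j|^2$ is the squared
$L^2$ norm of the velocity of the $j$th roll. We choose their phases so that the
reflection $x_1\mapsto-x_1$ acts by conjugation.

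\begin{Lem}\label{lem:cubic}
There are real numbers $a_j,b_j$ such that
\[
\mathcal C(z)=\big(z_1(-a_1I_1+b_1I_2),\ z_2(-b_2I_1-a_2I_2)\big).
\]
As $Pr\to0$, the quantities $a_j/Pr$ and $Pr\,b_j$ have finite positive limits.
\end{Lem}

\begin{proof}
The map $\mathcal C$ commutes with horizontal translations. The only ways to
write $m$ or $m+1$ as a sum of three elements of $\{\pm m,\pm(m+1)\}$ use a
cancelling pair. This gives the stated form, and reflection symmetry makes the
coefficients real.

Let $U=(u,\theta)$ be a single roll. Then $\mathcal P(u\cdot\nabla u)=0$, and
$u\cdot\nabla\theta$ is a nonzero multiple of $\sin2\pi x_2$. By antisymmetry,
\[
\langle\mathcal C(U),U\rangle=\langle B(U,U),\LL^{-1}B(U,U)\rangle
=-\frac{Pr\,Ra}{4\pi^2}\|u\cdot\nabla\theta\|_{L^2}^2 .
\]
This proves the claim for $a_j$.

For the $b_j$, let $B_0$ be the Euler nonlinearity and $\tB_0$ its
symmetrization. Let $u=u^1+u^2$ be the velocity of a sum of two nonzero rolls,
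with Stokes eigenvalues $K_j^2=k_j^2+\pi^2$. Then $B_0(u,u)=f_++f_-$, where
$f_\pm$ has horizontal wavenumber $k_2\pm k_1$ and Stokes eigenvalue
$K_\pm^2=(k_2\pm k_1)^2+4\pi^2$. Both terms are nonzero. Indeed, the curl of
$B_0(u,u)$ is $\pm(K_2^2-K_1^2)$ times the Jacobian of the two stream functions,
and the two components of that Jacobian carry the factors $k_2\mp k_1$.

Eliminating the temperature from $\LL h=-B(U,U)$, we find that the velocity of
$h$ is
\[
\frac1{Pr}\sum_\pm\frac{f_\pm}{d_\pm}+O(1),\qquad
d_\pm=K_\pm^2-Ra\,\frac{(k_2\pm k_1)^2}{K_\pm^4}>0 .
\]
The temperature of $h$ is $O(1/Pr)$, but temperatures enter $P_c$ with the weight
$Pr$. Hence, as $Pr\to0$,
\[
Pr\,b_1I_1I_2\to\sum_\pm\frac{T_1^\pm}{d_\pm},\qquad
-Pr\,b_2I_1I_2\to\sum_\pm\frac{T_2^\pm}{d_\pm},
\]
where $T_j^\pm=(\tB_0(u,f_\pm),u^j)_{L^2}$.

The Euler nonlinearity conserves energy and enstrophy. Apply both identities to
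$u+sf_\pm$ and take the terms linear in $s$:
\[
T_1^\pm+T_2^\pm=-\|f_\pm\|_{L^2}^2,\qquad
K_1^2T_1^\pm+K_2^2T_2^\pm=-K_\pm^2\|f_\pm\|_{L^2}^2 .
\]
Solving these equations gives
\[
T_1^\pm=\frac{K_\pm^2-K_2^2}{K_2^2-K_1^2}\|f_\pm\|_{L^2}^2,\qquad
T_2^\pm=-\frac{K_\pm^2-K_1^2}{K_2^2-K_1^2}\|f_\pm\|_{L^2}^2 .
\]
By \eqref{eq:k2} we have $K_1^2<K_2^2<3\pi^2<K_\pm^2$. Thus
$T_1^\pm>0>T_2^\pm$.
\end{proof}

Assume from now on that $Pr$ is small. Replace $z_1$ by $\sqrt{2b_2}\,z_1$ and
$z_2$ by $\sqrt{2b_1}\,z_2$, and put
\[
\gamma_1=a_1/b_2,\qquad\gamma_2=a_2/b_1 .
\]
The drift $G(z)$ of \eqref{eq:amp} is then the sum of $\mathcal C(z)$ and the
diagonal linear map with entries $-(1-\gamma_1)/2$ and $(1+\gamma_2)/2$.

By homogeneity of the noise, the two coordinates of $P_c\sigma W$ are independent
isotropic planar Brownian motions. The ratio of their variances has a finite
positive limit as $Pr\to0$. We define $\eps_0=\eps_0(Pr)$ and $\eta_1,\eta_2$ by
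requiring that, in law,
\begin{equation}\label{eq:eps0}
\eps_0P_c\sigma W=(\eta_1\beta_1,\eta_2\beta_2),\qquad\eta_1=Pr .
\end{equation}
By Lemma \ref{lem:cubic}, the hypothesis of Theorem \ref{thm:amp} holds with
$\gamma=Pr^2$ and with $M$ independent of $Pr$.

\subsection{Proof of Theorem \ref{thm:amp}}

The direction $v\in S^3$ of a tangent vector to \eqref{eq:amp} satisfies
\[
v'=DG(z)v-Q(z,v)v,\qquad Q(z,v)=DG(z)v\cdot v,
\]
and the logarithm of its length grows at the rate $Q$. We call $(z,v)$ the
projective process. Each of its stationary measures $\nu$ satisfies
$\int Q\,d\nu\le\lambda$.

\begin{proof}[Proof of Theorem \ref{thm:amp}]
\emph{Step 1: moments.} The drift of $I_1+I_2$ is
\begin{equation}\label{eq:I}
I_2-I_1-\sum_j\gamma_jI_j(I_j-1)+2\sum_j\eta_j^2 .
\end{equation}
So \eqref{eq:amp} has a unique stationary measure. It has a smooth positive
density and finite moments of all orders. In this step $\E$ denotes integration
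against it.

Apply the generator to $\sum_j(I_j-\log(I_j+r))$ and integrate. The functions
$\log(|z_j|^2+r)$ are subharmonic, so the second order terms contribute at most
$2\sum_j\eta_j^2$. Letting $r\to0$, we obtain
\[
\sum_j\gamma_j\E(I_j-1)^2\le2\sum_j\eta_j^2 .
\]
Hence $\E|z|^4\le C(M)$. Since \eqref{eq:I} has mean zero and
\[
\operatorname{div}G=I_2-I_1-\sum_j\gamma_j(2I_j-1),
\]
it follows that $|\E\operatorname{div}G|\le C(M)\gamma$.

\emph{Step 2: Fisher information.} Suppose that $\lambda\le\gamma$ along a
sequence $\gamma\to0$. Add to the equation for $v$ an independent spherical
Brownian motion with generator $\frac\alpha2\Delta_{S^3}$. The resulting elliptic
diffusion has a smooth positive stationary density $f(z,v)$. Every limit of these
densities as $\alpha\to0$ is stationary for the projective process. We may
therefore choose $\alpha<\gamma$ so that $\int Qf\le2\gamma$.

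The drift of $(z,v)$ has divergence $2\operatorname{div}G-4Q$. Testing the
stationary Fokker-Planck equation with $\log f$ gives the identity of
\cite{BBPS22a}:
\[
\sum_j\frac{\eta_j^2}2\int\frac{|\nabla_{z_j}f|^2}f
+\frac\alpha2\int\frac{|\nabla_vf|^2}f=\int(4Q-2\operatorname{div}G)f .
\]
The integration by parts is justified because the drift and its divergence are
square integrable against $f$; see \cite[Chapter 3]{BKRS15}. The right side is at
most $C(M)\gamma$. By the Cauchy-Schwarz inequality,
$\int|\nabla_zf|\le C(M)$.

By Step 1, a subsequence of the measures $f\,dz\,dv$ converges to a probability
measure $\nu_0$. Translating $\nu_0$ by $h$ in the variable $z$ changes it by at
most $C|h|$ in total variation. So $\nu_0$ is the total variation limit of its
mollifications in $z$. Consequently
\begin{equation}\label{eq:ac}
\nu_0\ll dz\otimes\bar\nu_0(dv),
\end{equation}
where $\bar\nu_0$ is the $v$-marginal of $\nu_0$. Moreover, $\nu_0$ is invariant
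under the projective lift of the flow $\varphi_\tau$ obtained by setting
$\gamma_j=\eta_j=0$ in \eqref{eq:amp}.

\emph{Step 3: shear.} The flow $\varphi_\tau$ preserves the arguments of
$z_1,z_2$ and the function
\[
\mathcal H=\sum_j(I_j-\log I_j).
\]
Every orbit with $2<\mathcal H<\infty$ is periodic. Its period $T(\mathcal H)$ is
analytic. It is not constant, since orbits with large $\mathcal H$ pass close to
the equilibrium $z=0$.

For each $v\ne0$, the function $z\mapsto D\mathcal H(z)v$ is analytic off the
axes and does not vanish identically. By \eqref{eq:ac}, for $\nu_0$-almost every
$(z,v)$ the orbit of $z$ is periodic and
\[
T'(\mathcal H(z))\,D\mathcal H(z)v\ne0 .
\]
Differentiating $\varphi_{nT(\mathcal H(z))}(z)=z$ in the direction $v$ gives
\[
D\varphi_{nT}(z)v=v-n\,T'(\mathcal H(z))\,(D\mathcal H(z)v)\,G_0(z),
\]
where $G_0(z)\ne0$ is the velocity of the flow. Thus $|D\varphi_\tau(z)v|\to\infty$
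as $\tau\to\infty$. On the other hand,
\[
D\mathcal H(\varphi_\tau z)D\varphi_\tau(z)v=D\mathcal H(z)v .
\]
Along almost every orbit of the projective flow, the function $D\mathcal H(z)v$
therefore starts at a nonzero value and tends to zero. This contradicts
Poincar\'e's recurrence theorem.
\end{proof}

We shall need to know that every stationary direction grows at the top rate.

\begin{Prop}\label{prop:FK}
Every stationary measure $\nu$ of the projective process satisfies
$\int Q\,d\nu=\lambda$.
\end{Prop}

\begin{proof}
We follow Furstenberg and Kifer \cite{FK83}. Suppose that some ergodic $\nu$ has
$\int Q\,d\nu<\lambda$. Let $\mathcal V(z)$ be the subspace of tangent vectors at
$z$ whose growth rate is almost surely less than $\lambda$. For almost every $z$
it is nontrivial and proper.

By the Markov property, the linearized flow maps $\mathcal V(z(0))$ into
$\mathcal V(z(\tau))$ almost surely. By stationarity it maps it onto
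$\mathcal V(z(\tau))$. The orthogonal projection $\Pi(z)$ onto $\mathcal V(z)$
therefore satisfies
\[
\E|\Pi(z(\tau))-\Pi(z(0))|^2\le C\tau^2
\]
for the stationary solution. Locally, the transition density of \eqref{eq:amp} is
at least $c\tau^{-2}$ at distances less than $\sqrt\tau$. So the local mean square
increments of $\Pi$ at scale $\sqrt\tau$ are $o(\tau)$, and $\Pi$ has zero
distributional gradient.

Hence $\mathcal V$ is a fixed subspace, invariant under every $DG(z)$. It is then
invariant under the part of $DG(z)$ which is odd in $z_1$, namely
\[
(v_1,v_2)\mapsto
\big(z_1\operatorname{Re}(\bar z_2v_2),\ -z_2\operatorname{Re}(\bar z_1v_1)\big).
\]
Take $v\in\mathcal V$ with, say, $v_2\ne0$. Choosing $z_2=v_2$, and $z_1\ne0$
orthogonal to $v_1$, we get $(z_1,0)\in\mathcal V$. One more application gives
$\{0\}\times\CC\subset\mathcal V$, and another gives
$\CC\times\{0\}\subset\mathcal V$. This is a contradiction.
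\end{proof}

\section{Return to the Critical Modes}\label{sec:return}

\subsection{An Anti-Concentration Estimate}

We first show that every perturbation is coupled to the critical modes through
some Fourier mode of the flow. Let $e^1,e^2\in E_c$ have temperature components
$\cos(k_1x_1)\sin\pi x_2$ and $\sin(k_1x_1)\sin\pi x_2$.

\begin{Lem}\label{lem:detect}
There are $r_*>0$ and $N_*$ with the following property. Let
\[
\|\ell^j-e^j\|_4\le r_*\quad(j=1,2),\qquad\|\xi\|=1,\qquad\|\xi\|_2\le R,
\]
with $R\ge2$. Then there are $j\in\{1,2\}$ and a normalized Laplace or Stokes
eigenfunction $\phi$, of wavenumber at most $R^{N_*}$, such that
\[
|\langle\ell^j,\tB(\phi,\xi)\rangle|\ge R^{-N_*} .
\]
\end{Lem}

\begin{proof}
Define $\Gamma^j\in H$ by
$\langle\Gamma^j,V\rangle=\langle\ell^j,\tB(V,\xi)\rangle$. Subscripts $u$ and
$\theta$ denote components. Integration by parts gives
\[
\Gamma^j_\theta=\xi_u\cdot\nabla\ell^j_\theta,\qquad
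\Gamma^j_u=Pr\,Ra\,\mathcal P(\xi_\theta\nabla\ell^j_\theta)
+O_{L^2}(\|\xi_u\|_{L^2}),
\]
up to a constant vector in the second formula. We also have
$\|\Gamma^j\|_1\le CR$. It therefore suffices to bound
$\chi=\|\Gamma^1\|+\|\Gamma^2\|$ from below by a power of $R$. We may assume
$\chi\le1$.

The Jacobian of $(\ell^1_\theta,\ell^2_\theta)$ is $C^1$-close to
$-\frac12k_1\pi\sin2\pi x_2$. The set where its modulus is below $s$ thus has
measure at most $Cs$. Split $\mathcal D$ into this set and its complement, and
use $H^1\subset L^4$. For every vector field $Y$ we obtain
\[
\|Y\|_{L^2}\le Cs^{-1}\sum_j\|Y\cdot\nabla\ell^j_\theta\|_{L^2}
+Cs^{1/4}\|Y\|_1 .
\]
Optimizing in $s$ gives
\begin{equation}\label{eq:loj}
\|Y\|_{L^2}\le
C\Big(\sum_j\|Y\cdot\nabla\ell^j_\theta\|_{L^2}\Big)^{1/5}\|Y\|_1^{4/5} .
\end{equation}
With $Y=\xi_u$ this yields $\|\xi_u\|_{L^2}\le CR\chi^{1/5}$.

Taking the curl of $\Gamma^j_u$, we see that
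$\nabla^\perp\xi_\theta\cdot\nabla\ell^j_\theta$ has $H^{-1}$ norm at most
$CR\chi^{1/5}$. Its $H^1$ norm is at most $CR$, so its $L^2$ norm is at most
$CR\chi^{1/10}$. Now \eqref{eq:loj} with $Y=\nabla^\perp\xi_\theta$ gives
$\|\nabla\xi_\theta\|_{L^2}\le CR\chi^{1/50}$. Hence
$1=\|\xi\|\le CR\chi^{1/50}$.
\end{proof}

\begin{Prop}\label{prop:anti}
There are $r_1>0$ and $N$ with the following property. Let $t\ge1/2$, $T\ge1$ and
$\eta>0$. On the event that $[t-\frac12,t]$ is $r_1$-calm,
\begin{multline*}
\Prb\Big([t,t+T]\text{ is $r_1$-calm and }\|\xi_c(t+T)\|\le\eta\|\xi(t)\|
\ \Big|\ \FF_t\Big)\\
\le\big(\Lambda(t-\tfrac12)/\eps\big)^Ne^{gT/8}\eta^{1/2} .
\end{multline*}
\end{Prop}

\begin{proof}
Put $\Lambda_0=\Lambda(t-\frac12)$. By Lemma \ref{lem:freq}, the frequency is at
most $C\Lambda_0$ on $[t-\frac12,t]$. So $\|\xi\|_{X^0}$ changes by a bounded
factor on $[t-1/(2\Lambda_0),t]$. Parabolic smoothing on that interval gives
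\[
\|\xi(t)\|_2\le C\Lambda_0^2\|\xi(t)\| .
\]
We now shift $t$ to $0$, regard $U(0)$ and $\xi(0)$ as deterministic, and
normalize $\|\xi(0)\|=1$.

Let $\kappa>0$ be a constant to be fixed at the end. Take $r_1$ and $\delta$ so
small that Lemma \ref{lem:cone} holds with this $\kappa$ on $2r_1$-calm
intervals, and that $Cr_1\|e^j\|\le r_*$ in part (iv). Put
\[
\Theta=\Lambda_0e^{\kappa T}/\eps .
\]
Below, $\Theta^{O(1)}$ denotes a power of $\Theta$ whose exponent does not depend
on $\kappa$. Since $\Theta\ge1/\eps$, constants and powers of $T$ can be absorbed
in such powers. Consider the function $\Xi(W)=\xi_c(T)$ of the noise.

\emph{Step 1: the derivative of $\Xi$ is large in one of finitely many
directions.} Shift $W$ by a Cameron-Martin path $h$. The first variation $V$ of
$U$ solves $V'=DF(U)V+\eps\sigma h'$ with $V(0)=0$. For $e'\in E_c$ and
$\ell(t)=J_{t,T}^*e'$,
\begin{equation}\label{eq:var}
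\langle e',\partial_h\Xi\rangle=\int_0^T\langle\ell(t),\tB(V(t),\xi(t))\rangle\,dt .
\end{equation}
The integrand is bounded by $C\|\ell\|_3\|V\|\|\xi\|$.

Let $\psi\ge0$ be a smooth bump of integral one, obtained by rescaling a fixed
function to $(0,s)$. Let $\phi$ be an eigenfunction of wavenumber at most
$M_0=(C\Lambda_0^2)^{N_*}$. Define $h=h_\phi$ by
\[
\eps\sigma h'=\psi'\phi-\psi\,\Pi_MDF(U(0))\phi .
\]
Then $V-\psi\phi$ solves the linearized equation with the source
\[
\psi\big[\tB(U(t)-U(0),\phi)+(I-\Pi_M)DF(U(0))\phi\big].
\]
Suppose that $[0,T]$ is $r_1$-calm. On $(0,s)$ the bracket then has norm at most
$CM_0^3(s^{1/3}+M^{-1})$. Hence
\[
\sup_{[0,T]}\|V-\psi\phi\|\le\Theta^{O(1)}(s^{1/3}+M^{-1}).
\]

Let $\ell^1,\ell^2$ be the adjoint solutions given by Lemma \ref{lem:cone}(iv)
for $e^1,e^2$. For $t\le s$, the equations and interpolation give
\[
\|\xi(t)-\xi(0)\|+\|\ell^j(t)-\ell^j(0)\|_3\le\Theta^{O(1)}s^{1/2} .
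\]
For $\ell=\ell^j$, the right side of \eqref{eq:var} therefore differs from
$\langle\ell^j(0),\tB(\phi,\xi(0))\rangle$ by at most
$\Theta^{O(1)}(s^{1/3}+M^{-1})$. Take $1/s$ and $M$ to be sufficiently large
powers of $\Theta$. Lemma \ref{lem:detect} then shows that
$\|\partial_{h_\phi}\Xi\|\ge\Theta^{-O(1)}$ for some $\phi$.

The $h_\phi$ are deterministic, and there are at most $\Theta^{O(1)}$ of them.
By the lower bound on the noise multipliers, their Cameron-Martin norms are at
most $\Theta^{O(1)}$. Normalize them to have norm one. We have shown that every
calm path satisfies
\begin{equation}\label{eq:large}
\|\partial_h\Xi\|\ge\Theta^{-N_1}
\end{equation}
for some $h$ in this finite family, where $N_1=O(1)$.

\emph{Step 2: disjoint translates.} Fix such an $h$ and a calm path $W$. By Lemma
\ref{lem:cone}(i) and a continuity argument, the solution driven by $W+yh$ stays
$2r_1$-calm for $|y|\le\Theta^{-O(1)}$. Duhamel's formula bounds the first two
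$y$-derivatives of $U$ in $H^5$, and those of $\xi$ in $H$, by $\Theta^{O(1)}$.
After increasing $N_1$, we therefore have
\[
\|\Xi(W+yh)-\Xi(W)-y\,\partial_h\Xi(W)\|\le\Theta^{N_1}y^2
\qquad\text{for }|y|\le\Theta^{-N_1}.
\]

Let $\mathcal A$ be the set of calm paths which satisfy \eqref{eq:large} and
$\|\Xi\|\le\eta$. If $W\in\mathcal A$ and
\[
5\eta\Theta^{N_1}\le|y|\le\tfrac12\Theta^{-2N_1},
\]
then $\|\Xi(W+yh)\|>\eta$, so $W+yh\notin\mathcal A$. Thus there are at least
$\Theta^{-3N_1}/(10\eta)$ pairwise disjoint translates $\mathcal A+yh$ with
$|y|\le1$. By the Cameron-Martin theorem and the Cauchy-Schwarz inequality, each
has probability at least $e^{-1}\Prb(\mathcal A)^2$. Hence
\[
\Prb(\mathcal A)\le\Theta^{O(1)}\eta^{1/2} .
\]
Summing over $h$ gives the bound $\Theta^N\eta^{1/2}$, with $N$ independent of
$\kappa$. Finally, choose $\kappa=g/(8N)$.
\end{proof}

\subsection{Long Time Bounds}

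From now on $U$ is the stationary solution, and $\xi(0)$ is a fixed smooth
nonzero vector.

\begin{Prop}\label{prop:moment}
For all sufficiently large $t$ we have $\E\Lambda(t)^8\le\delta^{-1}$.
\end{Prop}

\begin{proof}
By \eqref{eq:calm} there is $r_2>0$ such that $[t+\frac12,t+2]$ is $r_1$-calm
whenever $\|U(t)\|\le r_2$ and $\eps Z(t)\le r_2$. Fix $\bar\EE>0$, and then
$\rho>0$, so small that $\EE_\rho<\bar\EE$ implies $\|U\|\le r_2$, and that
$\bar\EE\ge2C\rho$ for the constant $C$ in \eqref{eq:exp}. Both are independent
of $\delta$. Put
\[
\Psi(t)=\Lambda(t)^8e^{K\EE_\rho(t)},\qquad
Y=e^{K\EE_\rho(t+2)}\sup_{t'\in[t,t+2]}\big(\Lambda(t')/\Lambda(t)\big)^8 .
\]
By \eqref{eq:freq}, the supremum is at most
$C\exp(C\int_t^{t+2}\|U\|_{X^1}^2)$. Fix $K$ large, independently of $\delta$.
Then \eqref{eq:exp}, applied with $K$ and with $2K$, gives
\begin{align*}
\E[Y\mid\FF_t]&\le\tfrac12e^{K\EE_\rho(t)}&&\text{if }\EE_\rho(t)\ge\bar\EE,\\
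\E[Y^2\mid\FF_t]&\le C&&\text{if }\EE_\rho(t)<\bar\EE .
\end{align*}
In the first case $\E[\Psi(t+2)\mid\FF_t]\le\frac12\Psi(t)$.

In the second case, consider the event on which
\begin{gather*}
\eps Z(t)\le r_2,\qquad\Lambda(t+\tfrac12)\le\Lambda(t)/\eps,\\
\|\xi_c(t+2)\|>(\eps/\Lambda(t))^{4N+2}\|\xi(t+1)\| .
\end{gather*}
Its complement has conditional probability $o(1)$ as $\delta\to0$, uniformly in
the state at time $t$. This follows from the bound on $Y^2$ and from Proposition
\ref{prop:anti} with $T=1$.

On this event $\EE_\rho(t+2)\le C$, and Lemma \ref{lem:freq} gives
\[
c\Lambda(t+2)-C\le\log\frac{\|\xi(t+1)\|_{X^0}}{\|\xi(t+2)\|_{X^0}}
\le C\log\frac{\Lambda(t)}\eps .
\]
On its complement we use the Cauchy-Schwarz inequality. This yields
\[
\E[\Psi(t+2)\mid\FF_t]\le C\log^8(\Lambda(t)/\eps)+o(1)\Lambda(t)^8 .
\]
In both cases, therefore,
\[
\E\Psi(t+2)\le\tfrac12\E\Psi(t)+C\log^8(1/\eps).
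\]
We have $\E\Psi(0)<\infty$ by \eqref{eq:exp}, so we may iterate this inequality.
Intermediate times are covered by the bounds on $Y$.
\end{proof}

\begin{Cor}\label{cor:good}
For all sufficiently large $t$, with probability at least $1-\delta^9$,
\begin{equation}\label{eq:good}
\|U_c\|\le C\beta,\qquad\|U_s\|\le C\beta^2,\qquad\|\xi_s\|\le C\beta\|\xi_c\|
\end{equation}
throughout $[t,t+\delta^{-2}]$.
\end{Cor}

\begin{proof}
Let $T=C_1\log(1/\delta)$, with $C_1$ large. By Corollary \ref{cor:stat} and
Proposition \ref{prop:moment}, the following hold outside an event of probability
$2\delta^{10}$:
\begin{itemize}
\item the interval $[t-2T-\frac12,t+\delta^{-2}]$ is $C\beta$-calm, and
$\|U_s\|\le C\beta^2$ on it;
\item $\Lambda(t-2T-\frac12)\le\delta^{-2}$.
\end{itemize}
Suppose that in addition $\|\xi_s(t-T)\|>\|\xi_c(t-T)\|$. Lemma
\ref{lem:cone}(iii) then gives
\[
\|\xi_c(t-T)\|\le2e^{-gT/2}\|\xi(t-2T)\| .
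\]
By Proposition \ref{prop:anti}, this has probability at most
$C\delta^{-4N}e^{-gT/8}\le\delta^{10}$. Otherwise Lemma \ref{lem:cone}(ii)
applies from time $t-T$ and gives \eqref{eq:good}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix $Pr$ so small that Theorem \ref{thm:amp} applies to the coefficients of
Section \ref{sec:amp}. Then the exponent $\lambda$ of \eqref{eq:amp} is positive.
With $\eps_0$ as in \eqref{eq:eps0}, put
\[
q_1=\frac{1-\gamma_1}{1+\gamma_2},\qquad q_2=\frac{2\eps_0}{1+\gamma_2} .
\]
Consider any sequence of parameters along which
\begin{equation}\label{eq:seq}
\delta\to0,\qquad\frac{\mu_2}{\delta^2}=\frac{1+\gamma_2}2,\qquad
\frac{\mu_1}{\delta^2}\to-\frac{1-\gamma_1}2,\qquad\frac\eps{\delta^2}\to\eps_0 .
\end{equation}
Uniqueness of the invariant measure is contained in Corollary \ref{cor:stat}. We
shall prove that
\begin{equation}\label{eq:goal}
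\liminf\lambda_1/\delta^2\ge\lambda .
\end{equation}
This implies the theorem, since a sequence of counterexamples with $c\to0$ and
$(Ra,L)\to(Ra_m,L_m)$ would satisfy \eqref{eq:seq}.

We identify $E_c$ with $\CC^2$ by the rescaled coordinates of Section
\ref{sec:amp}, continued smoothly in $(Ra,L)$. The Euclidean norm in these
coordinates is $|\cdot|$.

\subsection{A Normal Form}

Define
\[
\NN(U)=U_c-P_c\tB(U_c,\LL^{-1}U_s).
\]
The second term cancels the interaction between $U_c$ and $U_s$. Indeed, by
\eqref{eq:noquad} and \eqref{eq:cubic},
\[
D\NN(U)F(U)=\LL\NN(U)+\mathcal C(\NN(U))+R(U),
\]
where
\begin{align*}
R(U)={}&P_cB(U_s,U_s)
-P_c\tB\big(U_c,\LL^{-1}P_s[\tB(U_c,U_s)+B(U_s,U_s)]\big)\\
&-P_c\tB(P_cF(U),\LL^{-1}U_s)
+\LL(U_c-\NN(U))+\mathcal C(U_c)-\mathcal C(\NN(U)).
\end{align*}
All derivatives can be moved onto trigonometric polynomials, so $\NN$ and $R$ are
continuous polynomials on $H$.

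Assign weight one to $U_c$, and weight two to $U_s,\mu_1,\mu_2$. Every term of
$R$ then has weight at least four. Under \eqref{eq:good} it follows that
\[
|R(U)|\le C\beta^4,\qquad|DR(U)\xi|\le C\beta^3|\xi_c| .
\]

Put
\[
\tau=\delta^2t,\qquad z=\NN(U)/\delta,\qquad w=D\NN(U)\xi,\qquad v=w/|w|,
\]
with $v$ chosen arbitrarily when $w=0$. Let $\bar W(\tau)=\delta W(t)$. Note that
$\beta^4\delta^{-3}$ and $\beta^3\delta^{-2}$ are $O(\delta^{1/2})$. As long as
\eqref{eq:good} holds, It\^o's formula therefore gives
\begin{equation}\label{eq:approx}
\begin{aligned}
dz&=\big(G_\delta(z)+O(\delta^{1/2})\big)d\tau
 +\big(\eps\delta^{-2}P_c\sigma+O(\beta)\big)d\bar W,\\
dw&=\big(DG_\delta(z)w+O(\delta^{1/2}|w|)\big)d\tau+O(\delta|w|)\,d\bar W .
\end{aligned}
\end{equation}
The noise coefficients are estimated here in the Hilbert-Schmidt norm. The field
$G_\delta=\delta^{-2}\LL+\mathcal C$ is a cubic polynomial whose coefficients
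converge to those of $G$. By \eqref{eq:eps0} and \eqref{eq:seq}, the covariance
of the leading noise term converges to that in \eqref{eq:amp}. By Corollary
\ref{cor:stat}, all moments of $z$ are bounded uniformly in $t$ and $\delta$.

\subsection{Passage to the Limit}

Let
\[
\mathcal S=\tfrac12\log\big(|\xi_c|^2+\|\xi_s\|^2\big).
\]
It differs from $\log\|\xi\|$ by a bounded amount. Under \eqref{eq:good} we have
$\mathcal S=\log|w|+O(\beta^2)$.

At all times, the identity
$\langle B(\xi,U),\xi\rangle=-\langle B(\xi,\xi),U\rangle$ and Lemma
\ref{lem:freq} give
\[
|\mathcal S'|\le C(1+\|U\|)\frac{\|\xi\|_{X^1}^2}{\|\xi\|^2}
\le C(1+\|U\|)\Lambda^2 .
\]
Consider a block $[t,t+\delta^{-2}]$ with $t$ large. By Proposition
\ref{prop:moment}, the increment of $\mathcal S$ over this block has $L^2(\Prb)$
norm at most $C\delta^{-3}$. By Corollary \ref{cor:good}, the event that
\eqref{eq:good} fails in the block therefore contributes $O(\delta^{3/2})$ to the
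expected increment.

Let $\mathcal G$ be the generator of the projective process of \eqref{eq:amp},
and let $\Phi\in C_c^\infty(\CC^2\times S^3)$. Apply It\^o's formula to $\log|w|$
and to $\Phi(z,v)$, using \eqref{eq:approx}, up to the first time in the block at
which \eqref{eq:good} fails. Writing $[\,\cdot\,]$ for the increment over the
block, we obtain
\begin{equation}\label{eq:block}
\E[\mathcal S]=\E\int Q(z,v)\,d\tau+o(1),\qquad
\E[\Phi(z,v)]=\E\int\mathcal G\Phi(z,v)\,d\tau+o(1).
\end{equation}
The integrals run over the block, which has unit length in $\tau$. The errors
tend to zero with $\delta$, uniformly over all sufficiently late blocks.

Sum \eqref{eq:block} over $n$ consecutive blocks, divide by $n$, and let
$n\to\infty$ along a subsequence. The time-averaged laws of $(z,v)$ are tight, and
we let $\nu_\delta$ be their limit. By Kingman's theorem,
\[
\lambda_1=\lim_{t\to\infty}\frac1t\E\log\|J_t\|
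\ge\limsup_{t\to\infty}\frac1t\E\log\|\xi(t)\| .
\]
Hence
\[
\frac{\lambda_1}{\delta^2}\ge\int Q\,d\nu_\delta-o(1),\qquad
\int\mathcal G\Phi\,d\nu_\delta=o(1).
\]

The measures $\nu_\delta$ have uniformly bounded moments. Any limit point $\nu$
as $\delta\to0$ satisfies $\int\mathcal G\Phi\,d\nu=0$ for all $\Phi$. The
martingale problem for $\mathcal G$ is well posed, so $\nu$ is stationary by
Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK86}. Proposition \ref{prop:FK} now
gives $\int Q\,d\nu=\lambda$. Since $Q$ grows only quadratically in $z$, it
follows that $\int Q\,d\nu_\delta\to\lambda$. This proves \eqref{eq:goal}, and
with it Theorem \ref{thm:main}.\qed

\begin{footnotesize}
\begin{thebibliography}{BBPS22b}

\bibitem[BT73]{BT73} C.~Bardos and L.~Tartar. Sur l'unicit\'e r\'etrograde des
\'equations paraboliques et quelques questions voisines. \emph{Arch. Rational
Mech. Anal.}, 50, 1973.

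\bibitem[BG02]{BG02} P.~Baxendale and L.~Goukasian. Lyapunov exponents for small
random perturbations of Hamiltonian systems. \emph{Ann. Probab.}, 30, 2002.

\bibitem[BBPS22a]{BBPS22a} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith. A
regularity method for lower bounds on the Lyapunov exponent for stochastic
differential equations. \emph{Invent. Math.}, 227, 2022.

\bibitem[BBPS22b]{BBPS22b} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith.
Lagrangian chaos and scalar advection in stochastic fluid mechanics.
\emph{J. Eur. Math. Soc.}, 24, 2022.

\bibitem[BPS24]{BPS24} J.~Bedrossian and S.~Punshon-Smith. Chaos in stochastic 2d
Galerkin-Navier-Stokes. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem[BH04]{BH04} D.~Bl\"omker and M.~Hairer. Multiscale expansion of
invariant measures for SPDEs. \emph{Comm. Math. Phys.}, 251, 2004.

\bibitem[BN23]{BN23} D.~Bl\"omker and A.~Neam\c tu. Bifurcation theory for SPDEs:
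finite-time Lyapunov exponents and amplitude equations. \emph{SIAM J. Appl. Dyn.
Syst.}, 22, 2023.

\bibitem[BKRS15]{BKRS15} V.~Bogachev, N.~Krylov, M.~R\"ockner, and
S.~Shaposhnikov. \emph{Fokker-Planck-Kolmogorov Equations}. Amer. Math. Soc.,
2015.

\bibitem[Cad26]{Cad26} M.~Cadiot. The Navier-Stokes equations are chaotic.
arXiv:2612.09214.

\bibitem[CE23]{CE23} D.~Chemnitz and M.~Engel. Positive Lyapunov exponent in the
Hopf normal form with additive noise. \emph{Comm. Math. Phys.}, 402, 2023.

\bibitem[CZ26]{CZ26} D.~Chen and Y.~Zheng. Lagrangian chaos for the 2D Boussinesq
equations with a degenerate random forcing. arXiv:2603.26805.

\bibitem[CD96]{CD96} P.~Constantin and C.~R. Doering. Heat transfer in convective
turbulence. \emph{Nonlinearity}, 9, 1996.

\bibitem[CHLO84]{CHLO84} J.~Curry, J.~Herring, J.~Loncaric, and S.~Orszag. Order
and disorder in two- and three-dimensional B\'enard convection. \emph{J. Fluid
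Mech.}, 147, 1984.

\bibitem[EK86]{EK86} S.~Ethier and T.~Kurtz. \emph{Markov Processes:
Characterization and Convergence}. Wiley, 1986.

\bibitem[FGRT15]{FGRT15} J.~F\"oldes, N.~Glatt-Holtz, G.~Richards, and
E.~Thomann. Ergodic and mixing properties of the Boussinesq equations with a
degenerate random forcing. \emph{J. Funct. Anal.}, 269, 2015.

\bibitem[FGRW16]{FGRW16} J.~F\"oldes, N.~Glatt-Holtz, G.~Richards, and J.~P.
Whitehead. Ergodicity in randomly forced Rayleigh-B\'enard convection.
\emph{Nonlinearity}, 29, 2016. arXiv:1511.01247.

\bibitem[FP26]{FP26} J.~F\"oldes and J.~H. Park. A lower bound on the Nusselt
number in stochastically forced Rayleigh-B\'enard convection. arXiv:2611.32984.

\bibitem[FS21]{FS21} J.~F\"oldes and A.~Shirikyan. Rayleigh-B\'enard convection
with stochastic forcing localised near the bottom. arXiv:2111.06751.

\bibitem[FK83]{FK83} H.~Furstenberg and Y.~Kifer. Random matrix products and
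measures on projective spaces. \emph{Israel J. Math.}, 46, 1983.

\bibitem[HMS11]{HMS11} M.~Hairer, J.~C. Mattingly, and M.~Scheutzow. Asymptotic
coupling and a general form of Harris' theorem with applications to stochastic
delay equations. \emph{Probab. Theory Related Fields}, 149, 2011.

\bibitem[HPRY24]{HPRY24} M.~Hairer, S.~Punshon-Smith, T.~Rosati, and J.~Yoo.
Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D
stochastic Navier-Stokes equations. Preprint, 2024.

\bibitem[HR23]{HR23} M.~Hairer and T.~Rosati. Spectral gap for projective
processes of linear SPDEs. Preprint, 2023.

\bibitem[HS26]{HS26} M.~Hairer and D.~Stacy. Asymptotics of Lyapunov exponents
and phase transitions for fluids with degenerate forcing. arXiv:2607.05097.

\bibitem[KG83]{KG83} E.~Knobloch and J.~Guckenheimer. Convective transitions
induced by a varying aspect ratio. \emph{Phys. Rev. A}, 27, 1983.

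\bibitem[KS12]{KS12} S.~Kuksin and A.~Shirikyan. \emph{Mathematics of
Two-Dimensional Turbulence}. Cambridge University Press, 2012.

\bibitem[LLL26]{LLL26} Z.~Lian, R.~Liu, and K.~Lu. Unique ergodicity for the
projective process of the 2D Navier-Stokes equation with nondegenerate noise.
arXiv:2608.18075.

\bibitem[Lor63]{Lor63} E.~N. Lorenz. Deterministic nonperiodic flow.
\emph{J. Atmos. Sci.}, 20, 1963.

\bibitem[PSR26]{PSR26} S.~Punshon-Smith and T.~Rosati. Unique ergodicity of
projective cocycles over the 2D stochastic Navier-Stokes equations.
arXiv:2609.01697.

\bibitem[Ray16]{Ray16} Lord Rayleigh. On convection currents in a horizontal
layer of fluid, when the higher temperature is on the under side. \emph{Philos.
Mag.}, 32, 1916.

\bibitem[Seg62]{Seg62} L.~A. Segel. The non-linear interaction of two
disturbances in the thermal convection problem. \emph{J. Fluid Mech.}, 14, 1962.

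\end{thebibliography}
\end{footnotesize}

\end{document}
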